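\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\tE}{\widetilde{\mathbb E}}
\newcommand{\tP}{\widetilde{\mathbb P}}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\bt}{\mathbf t}
\newcommand{\bw}{\mathbf w}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Em}{Em}
\DeclareMathOperator{\osc}{osc}

\title{Analytic limit shapes and phase transitions for random permutations}
\author{Claude}
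\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Large deviation theory reduces the study of permutations biased by, or
conditioned on, pattern densities to a non-concave variational problem. We
describe the structure of its solutions for arbitrary patterns and at all
temperatures. Every optimizer for a Gibbs permutation model with uniform base
measure has a real analytic density. For any base measure the free energy $F$ is
piecewise analytic, the partition function is asymptotic to
$Cn^a(\log n)^be^{nF}$, and the permutations converge in law to a random
permuton, even at phase transitions.

We prove the corresponding statements for a uniform permutation conditioned on
an atypical density of a pattern, for every threshold in the lower tail and
almost every threshold in the upper tail. For several patterns, the entropy and
its maximizers are analytic on an open dense subset of the feasible region. This
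establishes, generically, a picture proposed by Kenyon, Kr\'al', Radin and
Winkler.

Finally, we show that every pattern of size at least $13$ produces a first-order
phase transition, and we prove a conjecture of Borga, Das, Mukherjee and Winkler
on symmetry breaking in a generalized Mallows model.
\end{abstract}
\maketitle

\section{Introduction}

A basic problem about random permutations is to describe those that contain
unusually many, or unusually few, copies of given patterns. The large deviation
principle (LDP) for uniform permutations \cite{Tra,Muk,KKRW} turns this into the
maximization of entropy under polynomial constraints. Borga, Das, Mukherjee and
Winkler \cite{BDMW} extended the LDP to non-uniform base measures and introduced
the associated \emph{Gibbs permutation models}.

The resulting variational problems are not concave, and they have been understood
only in special situations. These are the Mallows model \cite{Sta,SW}, the
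exactly solvable models of \cite{KKRW}, and, for general patterns, small
perturbations of the base measure \cite{BDMW}. From their exact and numerical
solutions, Kenyon, Kr\'al', Radin and Winkler observed that entropy maximizers at
interior points of a feasible region appear always to have finite entropy and
analytic densities, and usually to be unique \cite[Sections 1 and 2]{KKRW}. The
purpose of this paper is to give a general theory which needs neither exact
solvability nor a small parameter.

\subsection{Permutons and pattern densities}

We mostly follow the notation of \cite{BDMW}; see \cite{HKM,BFW} for background.
Let $\lambda$ be Lebesgue measure on $Q=[0,1]^2$. Let $\cM$ be the set of
probability measures on $Q$ with atomless marginals, with the weak topology. A
\emph{permuton} is an element of $\cM$ with uniform marginals. The image of
$\nu\in\cM$ under its two marginal distribution functions is a permuton
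$\cO(\nu)$. We write $\nu(f)=\int f\,d\nu$, and $D(\nu|\mu)$ for relative
entropy.

The relative order of $n$ independent points with law $\mu\in\cM$ is a random
permutation $\pi_{n,\mu}$, which is uniform when $\mu=\lambda$. For a
permutation $\pi$ of size $n$ put $\Em(\pi)=\frac1n\sum_i\delta_{(i/n,\pi(i)/n)}$.
Convergence of permutations means weak convergence of these measures.

For a pattern $\sigma$ of size $k$, let $h_\sigma(z_1,\dots,z_k)$ be the
indicator that the points $z_j$ have distinct abscissas, have distinct ordinates,
and form $\sigma$. Set $t_\sigma(\nu)=\nu^{\otimes k}(h_\sigma)$ and
$t_\sigma(\pi)=t_\sigma(\Em(\pi))$. Thus $t_\sigma(\pi)$ is $k!\,n^{-k}$ times
the number of copies of $\sigma$ in $\pi$.

Throughout, $\sigma_1,\dots,\sigma_d$ are fixed patterns of size at least $2$,
the largest size is $k$, and $\bt=(t_{\sigma_1},\dots,t_{\sigma_d})$. Let
$h_i(z_1,\dots,z_k)$ be the average of $h_{\sigma_i}$ over all subsets of the $k$
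points of the appropriate size, so that $t_{\sigma_i}(\nu)=\nu^{\otimes k}(h_i)$.
The first variation of $\bt$ at $\nu$ is the vector $\bw_\nu$ of functions
\[
 w_{i,\nu}(z)=k\int h_i(z,z_2,\dots,z_k)\,d\nu(z_2)\cdots d\nu(z_k).
\]
When $d=1$ we write $\sigma$, $t$ and $w_\nu$. For $\theta\in\R^d$ we put
$|\theta|=\sum_i|\theta_i|$.

\subsection{Gibbs random permutations at all temperatures}

\begin{definition}
Let $\mu\in\cM$ and $\theta\in\R^d$. The \emph{Gibbs random permutation}
$\pi_{n,\mu,\theta}$ has law
\[
 \P(\pi_{n,\mu,\theta}=\tau)=Z_n(\theta)^{-1}e^{n\theta\cdot\bt(\tau)}\,
 \P(\pi_{n,\mu}=\tau),
\]
where $Z_n(\theta)$ is the normalizing constant. The \emph{free energy} is
\begin{equation}\label{eq:F}
 F(\theta)=\max_{\nu\in\cM}\{\theta\cdot\bt(\nu)-D(\nu|\mu)\},
\end{equation}
and $\mathcal F(\theta)$ is the set of optimizers. A measure $\nu$ is
\emph{$\theta$-stationary} if $d\nu/d\mu$ is proportional to
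$\exp(\theta\cdot\bw_\nu)$.
\end{definition}

For $d=1$, it is shown in \cite[Section 1.3]{BDMW} that
$\frac1n\log Z_n\to F$, that optimizers are stationary, and that
$\pi_{n,\mu,\theta}$ approaches the set $\cO(\mathcal F(\theta))$. Convergence,
and differentiability of $F$, are obtained there for small $|\theta|$. Our first
two theorems hold for all $\theta$.

Call a permuton \emph{analytic} if it has a strictly positive density that
extends holomorphically to a neighborhood of the closed square $Q$ in
$\mathbb C^2$.

\begin{theorem}\label{thm:analytic}
Let $\mu=\lambda$ and $\theta\in\R^d$. Every $\theta$-stationary measure, and in
particular every element of $\mathcal F(\theta)$, is an analytic permuton.
\end{theorem}

\begin{theorem}\label{thm:gibbs}
Let $\mu\in\cM$ be arbitrary.
\begin{enumerate}[(i)]
\item For every $L$ there are a compact polytope $\cK$ in some $\R^N$ and a
function $\phi$, real analytic near $\{|\theta|\le L\}\times\cK$, such that
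$F(\theta)=\max_{\xi\in\cK}\phi(\theta,\xi)$ for $|\theta|\le L$. The set
$\mathcal F(\theta)$ is homeomorphic to the set of maximizing $\xi$, and has
finitely many connected components.
\item $F$ is real analytic outside a closed set which is locally contained in a
finite union of analytic submanifolds of dimension less than $d$. If $d=1$, a
bounded interval contains only finitely many phase transitions, and $F$ has a
convergent Puiseux expansion on either side of each of them.
\item For every $\theta$ there are $C>0$, a rational $a\ge0$ and an integer
$b\ge0$ such that
\[
 Z_n(\theta)\sim C\,n^a(\log n)^b\,e^{nF(\theta)}.
\]
\item For every $\theta$, the permutations $\pi_{n,\mu,\theta}$ converge in law
to a random permuton with values in $\cO(\mathcal F(\theta))$.
\end{enumerate}
\end{theorem}

\begin{remark}
Optimizers need not be isolated. Take $\mu=\lambda$, the patterns $123,231,312$,
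and $\theta=(\beta,\beta,\beta)$. The sum of the three densities is the
probability that three points have the same cyclic order in both coordinates. So
\eqref{eq:F} is invariant under rotation of the abscissa modulo $1$. The only
invariant permuton is $\lambda$, which is not optimal for large $\beta$. For such
$\beta$ every optimizer lies on a circle of optimizers.
\end{remark}

\subsection{Uniform permutations with an atypical proportion of patterns}

Let $\cR=\bt(\cM)$ be the \emph{feasible region}, and for $x\in\R^d$ set
\[
 I(x)=\inf\{D(\nu|\lambda):\nu\in\cM,\ \bt(\nu)=x\}.
\]
If $I(x)<\infty$ the infimum is attained, and we call the optimal measures the
\emph{minimizers at $x$}. They are permutons, by \eqref{eq:marg} below. Hence
$-I$ is the constrained entropy of \cite{KKRW}, and the minimizers are its
entropy maximizers.

For one pattern, $\cR=[0,\delta_{\max}]$, where $\delta_{\max}$ is the packing
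density, and the typical density is $p=1/k!$. In \cite[Section 1.4]{BDMW} the
conditioned permutation is shown to converge for thresholds close to $p$.

\begin{theorem}\label{thm:one}
For every pattern $\sigma$ there is an open set
$\mathcal D\subset(0,\delta_{\max})$ of full Lebesgue measure, containing
$(0,p]$, with the following properties.
\begin{enumerate}[(i)]
\item Every minimizer at a point of $\mathcal D$ is an analytic permuton. The
function $I$ is continuous on $\mathcal D$, and real analytic outside a discrete
subset of $\mathcal D$.
\item Let $\delta\in\mathcal D\setminus\{p\}$. Let $\mathcal A_n$ be the event
$\{t(\pi_{n,\lambda})\le\delta\}$ if $\delta<p$, and
$\{t(\pi_{n,\lambda})\ge\delta\}$ if $\delta>p$. There are $C>0$, a rational
$a\ge0$ and an integer $b\ge0$ such that
\[
 \P(\mathcal A_n)\sim C\,n^{a-1/2}(\log n)^b\,e^{-nI(\delta)}.
\]
\item Conditioned on $\mathcal A_n$, the uniform permutation $\pi_{n,\lambda}$
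converges in law to a random minimizer at $\delta$.
\end{enumerate}
\end{theorem}

After multiplication by $n!$, part (ii) counts the permutations in
$\mathcal A_n$ up to a factor $1+o(1)$. For several patterns we have the
following result.

\begin{theorem}\label{thm:several}
Suppose that $\cR$ has non-empty interior in $\R^d$. There is an open set
$U\subset\R^d$, contained and dense in $\cR$, such that $I$ is finite and real
analytic on $U$ and every minimizer at a point of $U$ is an analytic permuton.
\end{theorem}

So the analyticity observed in \cite{KKRW} holds generically, for all families of
patterns with a full-dimensional feasible region. We do not prove it at every
interior point; see Section~\ref{sec:open}. Uniqueness of the maximizers, which
is among the open problems of \cite{BFW}, cannot be added to the conclusion.

\begin{proposition}\label{prop:nonunique}
For the patterns $12,123,321$ there is a non-empty open subset of $U$ at every
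point of which there are at least two minimizers.
\end{proposition}

\subsection{Existence of phase transitions}

The Mallows model has no phase transition \cite{Sta,SW}, and the transitions
constructed in \cite{BDMW} come from a non-uniform base measure. We show that
with the uniform base measure \emph{every} long pattern has one.

\begin{theorem}\label{thm:long}
Let $\mu=\lambda$ and let $\sigma$ be any pattern of size $k\ge13$. Then $I$ is
not convex, and there is $\theta_c>0$ such that
\[
 F'(\theta_c-)<\frac5{k!}<\frac{5\,k!}{k^{k+4}\log k}<F'(\theta_c+).
\]
\end{theorem}

The pattern density therefore jumps by a factor of at least $k^{k-o(k)}$. This
resembles the degeneracy of exponential random graphs \cite{CD,RY}. It also
shows that the concavity of the entropy for a single pattern, stated in Section 3
of the arXiv version of \cite{KKRW}, fails for long patterns.

Our last result concerns inversions. Let $Q_1=[0,\frac12]^2$ and
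$Q_2=[\frac12,1]^2$. Let $\mu_\ell$ have density $1+\ell$ on $Q_1\cup Q_2$ and
$1-\ell$ elsewhere. Write $\mathcal G(\ell,\delta)$ for the set of minimizers of
$D(\cdot|\mu_\ell)$ under the constraint $t_{21}\ge\delta$. By
\cite[Section 1.5]{BDMW}, the set $\cO(\mathcal G(\ell,\delta))$ is a singleton
when $\ell=0$ or $\delta$ is close to $t_{21}(\mu_\ell)$. It is not a singleton
when $\ell=1$ and $\delta$ is close to $1$, nor when both are close to $1$. It is
conjectured in \cite[Section 1.6]{BDMW} that a non-uniqueness phase exists for
every $\ell>0$. We prove this.

\begin{theorem}\label{thm:ell}
Let $0<\ell<1$, $\kappa=\log\frac{1+\ell}{1-\ell}$ and
$s=\min\{\kappa/8,1/4\}$. Then $\cO(\mathcal G(\ell,\delta))$ has at least two
elements for every $\delta\in(1-s^2/2,1)$.
\end{theorem}

\subsection{Method and related work}

The proofs rest on two observations. The first is that the non-local
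Euler--Lagrange equation closes into an ordinary differential equation in a
Banach space, once we also record the densities of patterns with several marked
points on one vertical line. This is a two-dimensional relative of the expression
of subword counts by matrix products; see \cite{Ken}.

The second is that a point moving inside one cell of a grid changes its order
only relative to the points in the same row or column. Hence, after conditioning
on the numbers of points in the cells of a fine but fixed grid, every model is at
high temperature. The low-temperature behavior is then carried by an analytic
function of finitely many cell masses.

Finite-dimensional reductions for mean-field measures with degenerate maxima
appear in \cite{KT,Bol,BB}, and decompositions into nearly product measures in
\cite{Eld}. Theorem~\ref{thm:one}(ii) is of Bahadur--Rao type \cite{BR}, and its
proof uses the Fourier method of Stone and Breiman \cite{Sto,Bre}. The rank
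argument for Theorem~\ref{thm:several} is adapted from sub-Riemannian geometry
\cite{Agr,RT}, with changes needed because $I$ is only known to be lower
semicontinuous.

\subsection{Open problems}\label{sec:open}

\begin{itemize}
\item Is $\mathcal D=(0,\delta_{\max})$ for every pattern? At an exceptional
density, some minimizer $\nu$ satisfies $w_\nu\le\nu(w_\nu)$ on all of $Q$. It
would be a \emph{conditionally constant} permuton, in the sense of \cite{BDMW},
of finite entropy.
\item Does $U$ have full measure in $\cR$? Can a single pattern have two
minimizers at the same density?
\item Which patterns of size $3\le k\le12$ have a phase transition? Can a pattern
have infinitely many?
\end{itemize}

\medskip
\noindent\textbf{Organization of the paper.} Section~\ref{sec:analytic} proves
Theorem~\ref{thm:analytic}. Section~\ref{sec:grid} develops the reduction to
finitely many dimensions. It is applied to Gibbs permutations in
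Section~\ref{sec:gibbs} and to constrained permutations in
Section~\ref{sec:constrained}. Phase transitions are treated in
Section~\ref{sec:transitions}. Appendix~\ref{app} contains what we need from real
analytic geometry.

\section{Proof of the analyticity of the optimizers}\label{sec:analytic}

Put $H=\theta\cdot\bt$, $h=\sum_i\theta_ih_i$ and
$H'(\nu)=\theta\cdot\bw_\nu$. The kernel $h$ is symmetric and satisfies
$|h|\le|\theta|$. It depends only on the order relations among the abscissas and
among the ordinates of its arguments.

We use the following standard facts. The sublevel sets of $D(\cdot|\mu)$ are
compact subsets of $\cM$, and $\bt$ is weakly continuous at each point of $\cM$
\cite[Lemma 2.1]{BDMW}. In particular $I$ is lower semicontinuous. If $\nu\in\cM$
has marginals $\nu^x,\nu^y$, then
\[
 |w_{i,\nu}(x,y)-w_{i,\nu}(x',y')|\le k^2\big(\nu^x([x,x'])+\nu^y([y,y'])\big).
\]
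So $\bw_\nu$ is continuous on $Q$. If $\nu_j\to\nu$ in $\cM$, then
$\bw_{\nu_j}\to\bw_\nu$ pointwise, and by this bound also uniformly. Finally, the
chain rule for entropy gives (compare \cite[Proposition 4.2]{SW})
\begin{equation}\label{eq:marg}
 D(\nu|\lambda)=D(\cO(\nu)|\lambda)+D(\nu^x|\mathrm{Leb})+D(\nu^y|\mathrm{Leb}).
\end{equation}

\begin{lemma}\label{lem:mult}
Let $\Theta\subset\R^d$ be compact and convex, and let $D(\nu|\mu)<\infty$.
Suppose that, whenever $D(\nu'|\mu)<\infty$, the measures
$\nu_s=(1-s)\nu+s\nu'$ satisfy
\[
 D(\nu_s|\mu)-D(\nu|\mu)\ge\min_{\theta\in\Theta}\theta\cdot(\bt(\nu_s)-\bt(\nu))
\]
for all small $s>0$. Then $\nu$ is $\theta$-stationary for some
$\theta\in\Theta$.
\end{lemma}

\begin{proof}
Use the convexity of $D$, divide by $s$ and let $s\to0$. This gives
\[
 \max_{\theta\in\Theta}\big\{D(\nu'|\mu)-D(\nu|\mu)
 -(\nu'-\nu)(\theta\cdot\bw_\nu)\big\}\ge0 .
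\]
The expression in braces is convex in $\nu'$ and affine in $\theta$, and $\Theta$
is compact. By the minimax theorem \cite{Fan}, one $\theta\in\Theta$ makes it
non-negative for all $\nu'$. Thus $\nu$ maximizes
$\nu'\mapsto\nu'(\theta\cdot\bw_\nu)-D(\nu'|\mu)$. The unique maximizer of this
functional has density proportional to $\exp(\theta\cdot\bw_\nu)$.
\end{proof}

Taking $\Theta=\{\theta\}$ shows that the elements of $\mathcal F(\theta)$ are
$\theta$-stationary.

\begin{proof}[Proof of Theorem~\ref{thm:analytic}]
Let $\nu$ be $\theta$-stationary, with continuous density $g$. Then
$e^{-2k|\theta|}\le g\le e^{2k|\theta|}$. Regard $h$ as a function on
$(\R^2)^k$. For $1\le r\le k$, $x\in[0,1]$ and $\mathbf y\in[0,1]^r$ define
\[
 \Phi_r(x;\mathbf y)=\int\lim_{s\downarrow0}
 h\big((x+s,y_1),\dots,(x+rs,y_r),z_{r+1},\dots,z_k\big)\,
 d\nu(z_{r+1})\cdots d\nu(z_k).
\]
Thus $r$ marked points are placed, in a prescribed horizontal order,
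infinitesimally close to the vertical line at $x$. The function $\Phi_k$ does not
depend on $x$, and $g(x,y)=c\,e^{k\Phi_1(x;y)}$ for a constant $c$.

When $x$ is increased to $x+s$, the integrand changes only if some unmarked point
has its abscissa in $[x,x+s]$. As $g$ is bounded, every $\Phi_r$ is Lipschitz in
$x$, uniformly in $\mathbf y$, and so is $g$. The event that there are two such
points has probability $O(s^2)$. A single such point, at height $v$, passes from
immediately right of the marked points to immediately left of them. Therefore,
for $r<k$,
\begin{equation}\label{eq:ode}
 \partial_x\Phi_r(x;\mathbf y)=(k-r)\int_0^1
 \big[\Phi_{r+1}(x;v,\mathbf y)-\Phi_{r+1}(x;\mathbf y,v)\big]\,
 c\,e^{k\Phi_1(x;v)}\,dv,
\end{equation}
and the difference quotients converge uniformly in $\mathbf y$.

Together with $\partial_x\Phi_k=0$, this is an autonomous differential equation
for $(\Phi_1,\dots,\Phi_k)$. It takes place in the product of the complex Banach
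spaces of bounded Borel functions on $[0,1]^r$, $1\le r\le k$. Its vector field
is entire and bounded on bounded sets, and $|\Phi_r|\le|\theta|$ for
$x\in[0,1]$. By Picard iteration the solution extends holomorphically, with a
uniform bound, to a disc of fixed radius around each point of $[0,1]$. Hence the
functions $g(\cdot,y)$ extend holomorphically to a common neighborhood of
$[0,1]$, with a common bound $M$. Exchanging the coordinates gives the same
statement for the functions $g(x,\cdot)$.

We pass to joint analyticity by Bernstein's argument \cite{Ber}. Let $c_{ij}$ be
the coefficients of $g$ in the basis $T_i(2x-1)T_j(2y-1)$ of Chebyshev
polynomials. For some $q>1$, the two extensions give $|c_{ij}|\le4Mq^{-i}$ and
$|c_{ij}|\le4Mq^{-j}$. Hence $|c_{ij}|\le4Mq^{-(i+j)/2}$, and the Chebyshev
series converges uniformly on a complex neighborhood of $Q$.

Finally, by \eqref{eq:ode} and antisymmetry,
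\[
 \frac d{dx}\int_0^1g(x,y)\,dy=k(k-1)\iint
 \big[\Phi_2(x;v,y)-\Phi_2(x;y,v)\big]g(x,y)g(x,v)\,dy\,dv=0.
\]
So the first marginal is uniform, and likewise the second.
\end{proof}

\section{Reduction to finitely many dimensions}\label{sec:grid}

\subsection{Conditioning on a grid}

Fix $\mu\in\cM$ and $L\ge1$. Let $\eps\le(16k^3L)^{-1}$ be a positive constant
depending only on $k$ and $L$; it will be decreased once, in
Lemma~\ref{lem:R}. Choose $m$ with $e^{2kL}/m<\eps$. Cut $Q$ into $m$ columns
and into $m$ rows, each of $\mu$-mass $1/m$. The \emph{cells} are those
intersections of a row and a column that have positive $\mu$-mass; let there be
$N+1$ of them. The \emph{cross} of a cell is the union of its row and its column.
If $z,z'$ lie in the same cell $c$, then
\begin{equation}\label{eq:cross}
 h(z,z_2,\dots,z_k)=h(z',z_2,\dots,z_k)
 \quad\text{unless some $z_j$ lies in the cross of $c$.}
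\end{equation}

Let $\Xi$ be the set of positive probability vectors $\xi=(\xi_c)$, indexed by
the cells, whose row sums and column sums are all less than $\eps$. Dropping one
coordinate identifies $\Xi$ with an open subset of $\R^N$. It contains the
compact polytope $\cK$ defined by $e^{-2kL}\le\xi_c/\mu(c)\le e^{2kL}$.

\begin{proposition}\label{prop:grid}
Let $|\theta|<L$ and $\xi\in\Xi$.
\begin{enumerate}[(i)]
\item There is a unique probability measure $\nu=\nu_{\theta,\xi}$ with cell
masses $\xi$ such that, on each cell, $d\nu/d\mu$ is a constant multiple of
$\exp H'(\nu)$. Its log-density is a real analytic function of $(\theta,\xi)$
with values in the space of bounded functions on the union of the cells.
\item Every $\theta$-stationary measure equals $\nu_{\theta,\xi}$ for some $\xi$
in the interior of $\cK$.
\item If $d=1$ and $\mu=\lambda$, then $w_\nu$ is non-constant on some cell, and
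$\partial_\theta t(\nu_{\theta,\xi})>0$.
\end{enumerate}
\end{proposition}

\begin{proof}
$(i)$ Consider bounded Borel functions on the union of the cells, modulo
functions constant on each cell. They form a Banach space with the norm
$\max_c\osc_cu$, where $\osc_c u=\sup_cu-\inf_cu$. For such a $u$, let $\nu^u$
have cell masses $\xi$ and density proportional to $e^u$ on each cell. We look
for the fixed points of $u\mapsto H'(\nu^u)$.

Write $\nu=\nu^u$, and let $Pf$ be $f$ minus its $\nu$-average on each cell. The
derivative of our map at $u$ is $f\mapsto GPf$, where
\[
 Gf(z)=k(k-1)\int h(z,z_2,\dots,z_k)f(z_2)\,d\nu(z_2)\cdots d\nu(z_k).
\]
Each cross has $\nu$-mass less than $2\eps$, so \eqref{eq:cross} gives
\begin{equation}\label{eq:contr}
 \max_c\osc_cGf\le4k^3L\eps\|f\|_\infty\le\tfrac14\|f\|_\infty.
\end{equation}
Since $\|Pf\|_\infty\le\max_c\osc_cf$, the map is a contraction of the whole
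space. It is real analytic in $(\theta,\xi,u)$, being built from exponentials,
bounded multilinear maps and division by positive numbers. The analytic implicit
function theorem completes the proof.

$(ii)$ The density of a stationary measure lies between $e^{-2k|\theta|}$ and
$e^{2k|\theta|}$. So its cell masses lie in the interior of $\cK$, and we can
apply the uniqueness in $(i)$.

$(iii)$ For any $\nu\in\cM$ we have $\nu(w_\nu)=k\,t(\nu)$, whereas
\begin{equation}\label{eq:corner}
 w_\nu(0,0)=0\ \text{ if }\sigma(1)\ne1,\qquad
 w_\nu(0,1)=0\ \text{ if }\sigma(1)\ne k.
\end{equation}
Here $\nu$ has a positive density, so $t(\nu)>0$ and the continuous function
$w=w_\nu$ is not constant. Since $Q$ is connected, $w$ is not constant on every
cell, and $Pw\ne0$ in $L^2(\nu)$.

Differentiating $u=\theta w_\nu$ in $\theta$ gives $P\dot u=Pw+BP\dot u$, where
$B=PGP$. By \eqref{eq:contr}, $B$ has norm at most $\frac12$ on $L^\infty$. It is
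a symmetric integral operator, so by Schur's test the same bound holds on
$L^2(\nu)$. Hence
\[
 \partial_\theta t(\nu)=\langle w,P\dot u\rangle
 =\langle Pw,(1-B)^{-1}Pw\rangle\ge\tfrac23\|Pw\|_2^2>0.\qedhere
\]
\end{proof}

Let $\xi\in\Xi$ be such that $n\xi$ has integer entries, and put
$\nu=\nu_{\theta,\xi}$. Under $\tP$, take independent points $X_1,\dots,X_n$, of
which exactly $n\xi_c$ have law $\nu(\cdot\,|c)$ for each cell $c$. Let
$\Delta_n$ be their empirical measure and $\pi$ the permutation they form. Define
\[
 \eta_n=\Delta_n-\nu,\qquad S_n=n\,\eta_n(H'(\nu)),\qquad
 R_n=n\big(H(\Delta_n)-H(\nu)\big)-S_n.
\]
Note that $H(\Delta_n)=\theta\cdot\bt(\pi)$. The measure $\eta_n$ annihilates
functions constant on cells, so
$n\Delta_n(\log\frac{d\nu}{d\mu})=nD(\nu|\mu)+S_n$.

Write $\E$ for expectation when the points are independent with law $\mu$.
Changing measure from $\mu$ to $\nu$, we get, for any bounded function $f$ of
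$\Delta_n$,
\begin{equation}\label{eq:change}
 \E[f;\ \Delta_n\text{ has cell masses }\xi]
 =p_n(\xi)\,e^{-nD(\nu|\mu)}\,\tE[fe^{-S_n}].
\end{equation}
Here $p_n(\xi)$ is the probability that a multinomial vector with parameters
$n,\xi$ equals its mean. By Stirling's formula, locally uniformly in $\Xi$,
\begin{equation}\label{eq:stirling}
 p_n(\xi)\sim(2\pi n)^{-N/2}\prod\nolimits_c\xi_c^{-1/2}.
\end{equation}

\subsection{Fluctuations inside the cells}

In the next two lemmas the parameters of $\tP$ are $(\theta_n,\xi_n)$, and they
converge to $(\theta,\xi)$ with $|\theta|<L$ and $\xi\in\Xi$. We write
$\nu_n=\nu_{\theta_n,\xi_n}$ and $\nu=\nu_{\theta,\xi}$, while $H$ and $h$ are
taken at $\theta_n$. The densities of $\nu_n$ converge uniformly to that of
$\nu$. The index $n$ may run through a subsequence.

\begin{lemma}\label{lem:R}
If $\eps$ is small enough in terms of $k$ and $L$, the following hold.
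\begin{enumerate}[(i)]
\item For each $\kappa>0$ there are a finite partition $(E_j)$ of $Q$ and a
polynomial $q$ of degree at most $2$, depending only on $(\theta,\xi,\kappa)$,
such that $T_n=(\sqrt n\,\eta_n(E_j))_j$ satisfies
$\limsup_n\tE(R_n-q(T_n))^2\le\kappa$.
\item $\sup_n\tE\exp(2^{k+2}|R_n|)<\infty$.
\item There is $A(\theta,\xi)\in(0,\infty)$ such that, for every weakly
continuous function $f$ on the probability measures of $Q$,
\[
 \tE[f(\Em(\pi))e^{R_n}]\to A(\theta,\xi)\,f(\cO(\nu)).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
$(i)$ Expanding the polynomial $H$ gives
\[
 R_n=n\sum_{r=2}^k\binom kr\int h\,d\eta_n^{\otimes r}\,d\nu_n^{\otimes(k-r)}.
\]
Now $n\eta_n$ is a sum of $n$ independent centered signed measures of bounded
total variation. In the second moment of the $r$th integral, every term in which
some index occurs exactly once vanishes. So that second moment is $O(n^{-r})$.
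Hence $\tE R_n=O(1)$, and the terms with $r\ge3$ tend to $0$ in $L^2$.

The term $r=2$ is $n\eta_n^{\otimes2}(\Gamma_n)$, for symmetric kernels
$\Gamma_n$ converging uniformly to a bounded kernel $\Gamma$. Approximate
$\Gamma$ in $L^2(\nu\otimes\nu)$ by a symmetric step function $\Gamma'$ on a
partition $(E_j)$. Then $n\eta_n^{\otimes2}(\Gamma')$ is a quadratic form in
$T_n$. In $n\eta_n^{\otimes2}(\Gamma_n-\Gamma')$, the pairs of distinct indices
contribute a variable with second moment at most
$2\|\Gamma_n-\Gamma'\|_{L^2(\nu_n\otimes\nu_n)}^2$. The pairs of equal indices
contribute an average of independent bounded variables. This converges in $L^2$
to a constant, which we include in $q$.

$(ii)$ Put $\Lambda=2^{k+2}$, and let $Y_i$ be the change in $R_n$ when $X_i$ is
resampled. We use the exponential Efron--Stein inequality
\cite[Theorem 6.16]{BLM}, with parameters $\Lambda$ and $1/(2\Lambda)$, and then
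Jensen's inequality:
\[
 \tE e^{\pm\Lambda(R_n-\tE R_n)}
 \le\tE\exp\Big(2\Lambda^2\sum_i\tE[Y_i^2|X_1,\dots,X_n]\Big)
 \le\max_i\tE e^{2\Lambda^2nY_i^2}.
\]
Condition on the two values $z,z'$ of $X_i$, which lie in one cell $c$. Let
$\Delta'$ be the empirical measure in which $X_i$ is replaced by a third
independent copy, and set $\Psi(\rho)=H'(\rho)(z)-H'(\rho)(z')$. Taylor's formula
gives $\pm Y_i=\Psi(\Delta')-\Psi(\nu_n)+O(1/n)$. Discarding the tuples with a
repeated index gives $\tE\Psi(\Delta')=\Psi(\nu_n)+O(1/n)$.

Moving one point of $\Delta'$ within its cell changes $\Psi(\Delta')$ by
$O(1/n)$. If the point is outside the cross of $c$, the change is $O(\eps/n)$:
by \eqref{eq:cross}, one of the other arguments of $h$ must then lie in the
cross. Fewer than $2\eps n$ points lie in the cross. So the squares of these
bounds sum to at most $C_0\eps/n$, where $C_0$ depends only on $k$ and $L$. The
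bounded differences inequality yields
\[
 \tE\exp\Big(\frac{n\,(\Psi(\Delta')-\tE\Psi(\Delta'))^2}{C_0\eps}\Big)\le3.
\]
It therefore suffices to require $4\Lambda^2C_0\eps\le1$.

$(iii)$ By the central limit theorem, $T_n$ has a Gaussian limit depending only
on $(\theta,\xi)$ and the partition. By $(i)$, $R_n$ converges in law to a limit
depending only on $(\theta,\xi)$. By $(ii)$, $\tE e^{R_n}$ converges to a
positive finite limit.

The measure $\Em(\pi)$ is the image of $\Delta_n$ under its own marginal
distribution functions. Hoeffding's inequality, applied to finitely many
rectangles, therefore shows that for each neighborhood $\mathcal N$ of $\cO(\nu)$
\begin{equation}\label{eq:lln}
 \tP(\Em(\pi)\notin\mathcal N)=O(e^{-cn})\quad\text{for some }c>0.
\end{equation}
The claim follows from \eqref{eq:lln}, $(ii)$ and the Cauchy--Schwarz inequality.
\end{proof}

For conditioned permutations we need a local version of this lemma.

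\begin{lemma}\label{lem:local}
Let $d=1$, $\mu=\lambda$ and $\theta\ne0$. There is
$A^*(\theta,\xi)\in(0,\infty)$ such that, for every weakly continuous $f$,
\[
 \sqrt n\;\tE\big[f(\Em(\pi))\,e^{-S_n};\ S_n+R_n\ge0\big]
 \to A^*(\theta,\xi)\,f(\cO(\nu)).
\]
\end{lemma}

\begin{proof}
On the event considered, $e^{-S_n}\le e^{R_n}$. By \eqref{eq:lln} and
Lemma~\ref{lem:R}$(ii)$, we may therefore assume that $f=1$.

\emph{Step 1: a local limit theorem for $(S_n,T_n)$.}
Let $u=\theta w_\nu$. By Proposition~\ref{prop:grid}$(iii)$, $u$ is non-constant
on some cell $c_0$. If $X$ has law $\nu(\cdot\,|c_0)$, the support of $u(X)$
contains an interval, so $|\E e^{iyu(X)}|<1$ for $y\ne0$. Fix a partition as in
Lemma~\ref{lem:R}. Then $(S_n/\sqrt n,T_n)$ converges to a Gaussian vector
$(S,T)$, with $v=\operatorname{Var}S>0$.

For fixed $M$ and $\tau$ there are $C,c>0$ such that, for large $n$,
\[
 \big|\tE e^{iyS_n/\sqrt n+i\tau\cdot T_n}\big|\le Ce^{-cy^2}
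 \qquad(|y|\le M\sqrt n).
\]
To see this, keep only the factors coming from the points in $c_0$. Use a second
order expansion when $|y|/\sqrt n$ is small, and the strict inequality above
otherwise.

Let $f_0(s)=s^{-2}\sin^2s+(s+1)^{-2}\sin^2(s+1)$. This function is positive and
integrable, and its Fourier transform has compact support. Fourier inversion and
dominated convergence give, for all $\tau_0$ and $\tau$,
\[
 \sqrt n\,\tE\big[f_0(S_n)e^{i\tau_0S_n+i\tau\cdot T_n}\big]\to
 \frac1{\sqrt{2\pi v}}\int f_0(s)e^{i\tau_0s}ds\cdot\E[e^{i\tau\cdot T}|S=0].
\]
By L\'evy's continuity theorem,
\begin{equation}\label{eq:llt}
 \sqrt n\,\tP((S_n,T_n)\in\cdot)\to
 (2\pi v)^{-1/2}\,\mathrm{Leb}\otimes\mathrm{Law}(T|S=0),
\end{equation}
when tested against bounded continuous functions that vanish for large $|s|$.

The same inversion applies to the part $S'$ of the sum $S_n$ coming from any set
of indices that contains a fixed positive fraction of the points in $c_0$. Since
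$\mathbf 1_{[0,1]}\le Cf_0$, it gives
\begin{equation}\label{eq:conc}
 \sup_s\tP(S'\in[s,s+1])\le C/\sqrt n.
\end{equation}

\emph{Step 2: decoupling.}
Split the indices into $k+1$ groups, dividing the points of $c_0$ as evenly as
possible. For a set $J$ of groups, let $\tE_J$ integrate out their variables.
Suppose $V$ is a sum of functions each involving at most $k$ of the points. Every
summand misses some group, so $\prod_j(1-\tE_{\{j\}})V=0$. Thus $V$ is a signed
sum of the variables $\tE_JV$ with $J\ne\emptyset$. Each of these is independent
of an entire group, to which we apply \eqref{eq:conc}. We obtain
\begin{equation}\label{eq:dec}
 \sup_s\sqrt n\,\tP(S_n\in[s,s+1],\ |V|>r)
 \le C\max_{J\neq\emptyset}\tP\big(|\tE_JV|>2^{-k-1}r\big),
\end{equation}
with $C$ independent of $V$. By Jensen's inequality and Lemma~\ref{lem:R}, the
right side is at most $Ce^{-2r}$ for $V=R_n$. For $V=R_n-q(T_n)$ and large $n$,
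it is at most $C\kappa/r^2$.

\emph{Step 3: conclusion.}
Let $m_n=\sqrt n\,\tP((S_n,R_n)\in\cdot)$. Consider a compactly supported
Lipschitz test function. By the last bound, with $r=\kappa^{1/4}$, replacing
$R_n$ by $q(T_n)$ changes its integral by $O(\kappa^{1/4})$. Apply
\eqref{eq:llt} and let $\kappa\to0$. We find that $m_n$ converges vaguely to
$(2\pi v)^{-1/2}\mathrm{Leb}\otimes\rho$, where $\rho$ depends only on
$(\theta,\xi)$. The bound $Ce^{-2r}$ gives tightness in the second coordinate on
each strip, so $\rho$ is a probability measure.

The function $e^{-s}\mathbf 1\{s+r\ge0\}$ is almost everywhere continuous for the
limit measure. By \eqref{eq:conc} and \eqref{eq:dec}, the strip $j\le s\le j+1$
contributes at most $Ce^{-|j|}$ to its $m_n$-integral. So this integral converges
to $A^*=(2\pi v)^{-1/2}\int e^r\,d\rho(r)$, which is positive and finite.
\end{proof}

Both lemmas allow arbitrary convergent sequences of parameters. Hence the limits
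are continuous in $(\theta,\xi)$, and the convergence is locally uniform.

\section{Proofs of the applications to Gibbs random permutations}\label{sec:gibbs}

We use the following form of the LDP. Let $\Delta_n$ be the empirical measure of
$n$ independent points with law $\mu$. The map $\nu\mapsto(\bt(\nu),(\nu(c))_c)$
is continuous at every $\nu\ll\mu$. By Sanov's theorem and the contraction
principle \cite[Theorem 4.2.1 and the remarks following it]{DZ}, the image of
$\Delta_n$ under this map satisfies an LDP. Its good rate function is the minimum
of $D(\cdot|\mu)$ over the fiber.

\begin{proof}[Proof of Theorem~\ref{thm:gibbs}]
$(i)$ Apply Section~\ref{sec:grid} with $L+1$ in place of $L$, and set
\[
 \phi(\theta,\xi)=\theta\cdot\bt(\nu_{\theta,\xi})-D(\nu_{\theta,\xi}|\mu).
\]
This function is real analytic. It satisfies $\phi(\theta,\xi)\le F(\theta)$,
with equality exactly when $\nu_{\theta,\xi}$ is an optimizer. Optimizers are
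stationary. So by Proposition~\ref{prop:grid}$(ii)$, the continuous injection
$\xi\mapsto\nu_{\theta,\xi}$ maps the compact set of maximizers of
$\phi(\theta,\cdot)$ onto $\mathcal F(\theta)$. These maximizers lie in the
interior of $\cK$. They form a definable set in the sense of Appendix~\ref{app},
which has finitely many components.

$(ii)$ By $(i)$, the restriction of $F$ to $\{|\theta|\le L\}$ is definable. The
statement follows from the facts recalled in Appendix~\ref{app}.

$(iii)$ and $(iv)$ Let $f$ be weakly continuous. We have
\[
 Z_n(\theta)\,\E f(\Em(\pi_{n,\mu,\theta}))
 =\E\big[f(\Em(\pi_{n,\mu}))e^{nH(\Delta_n)}\big].
\]
By the LDP and Varadhan's upper bound, the samples whose cell masses lie outside
$\cK$ contribute $O(e^{n(F(\theta)-c)})$ for some $c>0$. By \eqref{eq:change},
the remaining samples contribute
\[
 \sum_{\xi\in\cK\cap n^{-1}\mathbb Z^N}
 p_n(\xi)\,e^{n\phi(\theta,\xi)}\,\tE[f(\Em(\pi))e^{R_n}].
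\]
Use \eqref{eq:stirling}, Lemma~\ref{lem:R}$(iii)$, and Lemma~\ref{lem:laplace}
with $\psi=F(\theta)-\phi(\theta,\cdot)$ on $\Xi$. The sum equals
\[
 n^a(\log n)^be^{nF(\theta)}\Big((2\pi)^{-N/2}\int
 f(\cO(\nu_{\theta,\xi}))\,A(\theta,\xi)\prod\nolimits_c\xi_c^{-1/2}\,
 d\omega(\xi)+o(1)\Big),
\]
where $\omega$ is a non-zero measure on the maximizers, and $a,b,\omega$ do not
depend on $f$. Taking $f=1$ proves $(iii)$. Dividing by this case proves $(iv)$.
\end{proof}

\section{Proofs of the applications to constrained permutations}
\label{sec:constrained}

Unless stated otherwise, $\mu=\lambda$ in this section. Given $L$, take the grid
associated with $L+1$ and define
\[
 I_L(x)=\min\{D(\nu_{\theta,\xi}|\lambda):
 |\theta|\le L,\ \xi\in\cK,\ \bt(\nu_{\theta,\xi})=x\}.
\]
This is a definable function with a compact domain. By
Proposition~\ref{prop:grid}$(ii)$,
\begin{equation}\label{eq:IL}
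 I(x)=I_L(x)\quad\text{if some minimizer at $x$ is $\theta$-stationary with
 $|\theta|\le L$.}
\end{equation}

Call $x$ \emph{calm} if $I(x)<\infty$ and, for some $C$, we have
$I(y)\ge I(x)-C|y-x|$ for all $y$ near $x$. By Lemma~\ref{lem:mult}, with
$\Theta$ a large ball, every minimizer at a calm point is stationary.

Calm points are dense in $\cR$. Indeed, approximating measures by step densities
shows that $\{I<\infty\}$ is dense in $\cR$. If $I(x_0)<\infty$, then a minimum
point of $y\mapsto I(y)+C|y-x_0|$ is calm and lies within $I(x_0)/C$ of $x_0$.

\subsection{One pattern}

\begin{lemma}\label{lem:tail}
Let $d=1$, $\mu\in\cM$ and $\varsigma\in\{1,-1\}$. Suppose that $\nu$ has finite
entropy, satisfies $t(\nu)=\delta$, and minimizes $D(\cdot|\mu)$ on
$\{\varsigma t\ge\varsigma\delta\}$. Suppose also that
$\varsigma(\eta-\nu)(w_\nu)>c>0$ for some probability measure $\eta$ with
$D(\eta|\mu)<\infty$. Then $\nu$ is $\theta$-stationary for some $\theta$ with
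$0\le\varsigma\theta\le D(\eta|\mu)/c$.
\end{lemma}

\begin{proof}
Let $\nu_s$ be as in Lemma~\ref{lem:mult}. For small $r,s\ge0$ we have
$\varsigma t((1-r)\nu_s+r\eta)\ge\varsigma t(\nu_s)+cr$. The choice
$r=(\varsigma(\delta-t(\nu_s)))_+/c$ makes this mixture admissible, so
$D(\nu|\mu)\le D(\nu_s|\mu)+rD(\eta|\mu)$. This is the hypothesis of
Lemma~\ref{lem:mult} for $\Theta=\varsigma\,[0,D(\eta|\mu)/c]$.
\end{proof}

If $\mu$ has full support, a suitable $\eta$ exists as soon as
$\varsigma(w_\nu-\nu(w_\nu))$ is positive at one point of $Q$. One takes for
$\eta$ the measure $\mu$ conditioned on a small square around that point.

\begin{proof}[Proof of Theorem~\ref{thm:one}]
$(i)$ Suppose $\nu$ has finite entropy and $t(\nu)\ne p$. The segment from $\nu$
to $\lambda$ passes through every intermediate pattern density, with entropy
strictly less than that of $\nu$. Hence $I$ is finite on $(0,\delta_{\max})$ and
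strictly monotone on each side of $p$. Moreover, if $\varsigma$ is the sign of
$\delta-p\neq 0$, then the minimizers at $\delta$ are exactly the minimizers of
$D(\cdot|\lambda)$ on $\{\varsigma t\ge\varsigma\delta\}$.

Let $\mathcal D$ be the set of $\delta\in(0,\delta_{\max})$ at which all
minimizers are stationary. These minimizers are analytic by
Theorem~\ref{thm:analytic}. A monotone function is differentiable almost
everywhere, and points of differentiability are calm. So $\mathcal D$ has full
measure. If $0<\delta<p$, then \eqref{eq:corner} shows that every minimizer has a
corner where $w_\nu=0<\nu(w_\nu)$. So $\delta\in\mathcal D$ by
Lemma~\ref{lem:tail}. Also $p\in\mathcal D$, since $\lambda$ is $0$-stationary.

Let $\delta\in\mathcal D$ and let $\nu$ be a minimizer at $\delta$. It has full
support, and $w_\nu$ is not constant by \eqref{eq:corner}. So there are measures
$\eta_+,\eta_-$ of finite entropy with $\pm(\eta_\pm-\nu)(w_\nu)>0$. Mixing $\nu$
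with them shows that $I$ is upper semicontinuous at $\delta$, hence continuous.

Now let $\delta_j\to\delta$, and let $\nu_j$ be a minimizer at $\delta_j$. Along
a subsequence, $\nu_j$ converges to a minimizer $\nu$ at $\delta$, and
$w_{\nu_j}\to w_\nu$ uniformly. For large $j$ with $\delta_j\ne p$,
Lemma~\ref{lem:tail} applies to $\nu_j$, with the measures $\eta_\pm$ belonging
to $\nu$ and a fixed $c$. It follows that there is $L$ such that, for all
$\delta'$ near $\delta$,
\begin{equation}\label{eq:bounded}
 \text{every minimizer at $\delta'$ is $\theta$-stationary with $|\theta|<L$ and
 $\theta(\delta'-p)\ge0$.}
\end{equation}
Thus $\mathcal D$ is open. By \eqref{eq:IL}, $I$ is definable near $\delta$, so
it is analytic near $\delta$ outside a finite set.

$(ii)$ and $(iii)$ Take $L\geq1$ as in \eqref{eq:bounded}, and the corresponding
grid. Define
\[
 \Omega=\{\xi\in\Xi:\ t(\nu_{\theta,\xi})=\delta
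 \text{ for some $\theta$ with }0<\varsigma\theta<L\}.
\]
By Proposition~\ref{prop:grid}$(iii)$, the solution $\theta=\theta(\xi)$ is
unique, $\Omega$ is open, and $\theta(\xi)$ is analytic. Put
$\nu_\xi=\nu_{\theta(\xi),\xi}$ and $\psi(\xi)=D(\nu_\xi|\lambda)-I(\delta)\ge0$.

A minimizer at $\delta$ differs from $\lambda$, so its multiplier in
\eqref{eq:bounded} is non-zero. Hence the zero set of $\psi$ consists precisely
of the vectors of cell masses of the minimizers. In particular it is non-empty
and compact. Let $\cK'\subset\Omega$ be a compact neighborhood of it. By the LDP,
the part of $\mathcal A_n$ on which the cell masses lie outside $\cK'$ has
probability $O(e^{-n(I(\delta)+c)})$ for some $c>0$.

For $\xi\in\cK'$ we use $\tP$ with parameters $(\theta(\xi),\xi)$. Then
$S_n+R_n=n\theta(\xi)(t(\pi)-\delta)$, so $\mathcal A_n$ becomes the event
$\{S_n+R_n\ge0\}$. By \eqref{eq:change}, up to the error just estimated,
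\[
 \E[f(\Em(\pi_{n,\lambda}));\mathcal A_n]
 =e^{-nI(\delta)}\sum_{\xi\in\cK'\cap n^{-1}\mathbb Z^N}p_n(\xi)e^{-n\psi(\xi)}\,
 \tE\big[f(\Em(\pi))e^{-S_n};S_n+R_n\ge0\big].
\]
By \eqref{eq:stirling} and Lemmas~\ref{lem:local} and~\ref{lem:laplace}, this
equals
\[
 n^{a-1/2}(\log n)^be^{-nI(\delta)}\Big((2\pi)^{-N/2}\int f(\nu_\xi)\,
 A^*(\theta(\xi),\xi)\prod\nolimits_c\xi_c^{-1/2}\,d\omega(\xi)+o(1)\Big).
\]
Here we used that $\cO(\nu_\xi)=\nu_\xi$ on the support of $\omega$. Take $f=1$
for $(ii)$, and divide by this case for $(iii)$.
\end{proof}

\subsection{Several patterns}

The following lemma replaces the continuity of $I$.

\begin{lemma}\label{lem:quasi}
Suppose that $\cR$ has non-empty interior and $I(x)<\infty$. There are non-empty
open sets $O_j\subset\R^d$ such that
\[
 \sup_{y\in O_j}\big(|y-x|+|I(y)-I(x)|\big)\to0.
\]
\end{lemma}

\begin{proof}
Let $\Sigma_l$ be the simplex of probability densities that are constant on the
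dyadic squares of side $2^{-l}$. The map $\bt$ is polynomial on $\Sigma_l$. So
the Zariski closures of the sets $\bt(\Sigma_l)$ form an increasing chain of
irreducible varieties, and such a chain stabilizes. The union of these sets is
dense in $\cR$, so the final variety is the whole space. Hence, for some $l$, the
differential of $\bt|_{\Sigma_l}$ has rank $d$ at an interior point $\rho_0$.

Let $\nu$ be a minimizer at $x$. Consider the differential of $\bt$ at
$(1-s)\nu+s\rho_0$ in the directions tangent to $\Sigma_l$. One of its
$d\times d$ minors is a polynomial in $s$ that does not vanish at $s=1$. So it
does not vanish for any sufficiently small $s>0$. For such $s$, the set
$\bt((1-s)\nu+s\Sigma_l)$ contains a non-empty open set. This set lies within
$O(s)$ of $x$, and on it $I\le I(x)+O(s)$ by convexity of entropy. The matching
lower bound is the lower semicontinuity of $I$.
\end{proof}

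\begin{proof}[Proof of Theorem~\ref{thm:several}]
Let $U$ be the set of points that have a neighborhood in $\R^d$ on which $I$ is
finite and real analytic. Points of $U$ are calm, so their minimizers are
analytic permutons by Theorem~\ref{thm:analytic}. We must show that $U$ meets
every open set $O$ that meets $\cR$. By Lemma~\ref{lem:quasi} we may shrink $O$
and assume that $O\subset\cR$.

For $\nu\in\cM$, let $r(\nu)$ be the rank of the linear map
$\theta\mapsto\theta\cdot\bw_\nu$ from $\R^d$ to $C(Q)$ modulo constants. This
map depends continuously on $\nu$, so $r$ is lower semicontinuous. For calm $x$,
let $r(x)$ be the least rank of a minimizer at $x$. Choose a calm point
$\hat x\in O$ at which $r(x)$ takes its largest value $\hat r$. Let
$O_j\subset O$ be the sets given by Lemma~\ref{lem:quasi} for $\hat x$.

We claim that, for some $j$, every calm point of $O_j$ has a minimizer that is
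$\theta$-stationary with $|\theta|\le j$. Suppose not. For each $j$ choose a calm
$x_j\in O_j$ violating this, and a minimizer $\nu_j$ at $x_j$ with
$r(\nu_j)\le\hat r$. It is $\theta_j$-stationary for some $\theta_j$ orthogonal
to the kernel of its linear map, and necessarily $|\theta_j|>j$.

Pass to a subsequence along which $\nu_j\to\nu$ and $\theta_j/|\theta_j|\to e$.
Since $I(x_j)\to I(\hat x)$, the limit $\nu$ is a minimizer at $\hat x$. It is
therefore stationary and has full support, and $r(\nu)\ge\hat r$. By
semicontinuity, $r(\nu_j)=r(\nu)=\hat r$ for large $j$, so the kernels converge.
Thus $e$ is a non-zero vector orthogonal to the limiting kernel, and
$e\cdot\bw_\nu$ is not constant.

However, the density of $\nu_j$ is proportional to $\exp(|\theta_j|f_j)$, where
$f_j\to e\cdot\bw_\nu$ uniformly and $|\theta_j|\to\infty$. So $\nu$ is carried
by the set where $e\cdot\bw_\nu$ is maximal. This is a proper closed subset of
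$Q$, which is a contradiction. The claim is proved.

For this $j$, \eqref{eq:IL} gives $I=I_j$ at all calm points of $O_j$. These are
dense in $O_j$, so the compact domain of $I_j$ contains $O_j$. Being definable,
$I_j$ is real analytic on a non-empty open set $O'\subset O_j$. Let $x\in O'$.
Points of $O'$ are limits of calm points, so $I(x)\le I_j(x)<\infty$ by lower
semicontinuity. By Lemma~\ref{lem:quasi} there are calm points $y\to x$ with
$I(y)\to I(x)$. Hence $I(x)=\lim I_j(y)=I_j(x)$, and so $O'\subset U$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:nonunique}]
The feasible region of the six patterns of size $3$ has dimension $5$
\cite{GKMP}. The densities $t_{12},t_{123},t_{321}$ and the constant $1$ are
linearly independent combinations of those six densities. So $\cR$ has non-empty
interior.

Let $x^*=(\frac49,0,\frac13)$, and let $\gamma$ be a permuton with
$\bt(\gamma)=x^*$. Put $A=t_{132}(\gamma)+t_{213}(\gamma)$ and
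$B=t_{231}(\gamma)+t_{312}(\gamma)$. Then $A+B=\frac23$ and
$2A+B=3t_{12}(\gamma)=\frac43$, so $B=0$. The samples of $\gamma$ avoid
$123,231,312$, so they are direct sums of at most two decreasing permutations.
They converge to $\gamma$, which is therefore a direct sum of two decreasing
segments. The value of $t_{12}$ forces their masses to be $\frac13$ and
$\frac23$, in either order. Both orders do give $x^*$.

Neither of these permutons is invariant under the half-turn of $Q$. The invariant
permutons form a compact set, so its image under $\bt$ misses a neighborhood of
$x^*$. This neighborhood meets $U$. The half-turn preserves entropy and the three
densities. So, at points of this neighborhood, it maps each minimizer to a
different one.
\end{proof}

\section{Proofs of the existence of phase transitions}\label{sec:transitions}

\subsection{Long patterns}

\begin{proof}[Proof of Theorem~\ref{thm:long}]
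Let $\nu\ll\lambda$ be at total variation distance $\eta$ from $\lambda$. Then
$\nu\le\lambda+\eta\nu'$ for some probability measure $\nu'$.

Given $j$ fixed points, the probability that $k-j$ further uniform points
complete them to $\sigma$ is at most $1/(k-j)!$. Indeed, condition on the set of
abscissas and the set of ordinates of the uniform points. Their matching is
uniform, and different matchings give different patterns. Consequently
\[
 t(\nu)\le\sum_{j=0}^k\binom kj\frac{\eta^j}{(k-j)!}
 \le p\sum_{j=0}^k\frac{(k^2\eta)^j}{j!}\le p\,e^{k^2\eta}.
\]
By Pinsker's inequality $D(\nu|\lambda)\ge2\eta^2$, so
\begin{equation}\label{eq:gap}
 t(\nu)\ge5p\quad\Longrightarrow\quad
 D(\nu|\lambda)\ge2(\log5)^2k^{-4}>5k^{-4}.
\end{equation}

Let $\nu^*$ be uniform on the $k$ squares of side $1/k$ that form the diagram of
$\sigma$. Then $D(\nu^*|\lambda)=\log k$ and $t^*:=t(\nu^*)\ge k!/k^k$. Put
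$\delta_k=5\,k!/(k^{k+4}\log k)$, so that $\delta_k<t^*$. The inequality
$5p<\delta_k$ says that $b_k:=(k!)^2/k^{k+4}$ exceeds $\log k$. This holds for
$k\ge13$, because $b_{13}>4>\log13$ and
$b_{k+1}/b_k=(k+1)(1+1/k)^{-k-4}>3$.

Suppose $5p\le\delta\le\delta_k$, and write $\delta=(1-\beta)p+\beta t^*$. Then
\begin{equation}\label{eq:chord}
 \beta\log k\le\frac{\delta}{t^*}\log k\le5k^{-4}<I(\delta),
\end{equation}
by \eqref{eq:gap}. Since $I(p)=0$ and $I(t^*)\le\log k$, the function $I$ is not
convex.

Moreover, no optimizer $\nu$, for any $\theta$, has $t(\nu)=\delta$. Otherwise
compare $\nu$ with $\lambda$ and with $\nu^*$ in \eqref{eq:F}, and average the
two inequalities with weights $1-\beta$ and $\beta$. This gives
$D(\nu|\lambda)\le\beta\log k$, contrary to \eqref{eq:chord}.

The one-sided derivatives of the convex function $F$ are the extreme values of
$t$ on $\mathcal F(\theta)$. They therefore avoid $[5p,\delta_k]$. They equal $p$
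at $\theta=0$, and they exceed $\delta_k$ for large $\theta$, because
$F(\theta)\ge\theta t^*-\log k$. So $F'$ jumps over this interval at some
$\theta_c>0$.
\end{proof}

\subsection{The generalized Mallows model}

\begin{proof}[Proof of Theorem~\ref{thm:ell}]
Let $\nu\in\mathcal G(\ell,\delta)$, and suppose that
$\cO(\mathcal G(\ell,\delta))$ consists of the single permuton $\gamma$. The
problem is invariant under the half-turn of $Q$, so $\gamma$ is invariant too.

We have $t_{21}(\mu_\ell)\le1-2\mu_\ell(Q_1)\mu_\ell(Q_2)\le\frac78<\delta$.
Mixing with $\mu_\ell$ therefore shows that $t_{21}(\nu)=\delta$. Since
$w_\nu(0,1)=2>\nu(w_\nu)$, Lemma~\ref{lem:tail} shows that $\nu$ is stationary.
Thus $d\nu/d\mu_\ell$ is continuous and positive.

Let $F_1,F_2$ be the marginal distribution functions of $\nu$, and put
$(x_0,y_0)=(F_1(\frac12),F_2(\frac12))$. The density $g$ of $\gamma$ satisfies
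\[
 g(F_1(x),F_2(y))=\frac{d\nu}{d\mu_\ell}(x,y)\,
 \frac{d\mu_\ell}{d\lambda}(x,y)\,\frac1{F_1'(x)F_2'(y)}.
\]
At every interior point of $Q$ it has a positive limit from each of the four
quadrants. In the ratio
\[
 \frac{g(x-,y-)\,g(x+,y+)}{g(x-,y+)\,g(x+,y-)}
\]
the continuous factor and the one-variable factors cancel. The ratio equals
$e^{2\kappa}$ at $(x_0,y_0)$, and $1$ at every other point. Thus $\gamma$
determines $(x_0,y_0)$, and its symmetry forces $x_0=y_0=\frac12$.

It follows that $\nu(Q_1)=\nu(Q_2)$. From $1-\delta\ge2\nu(Q_1)\nu(Q_2)$ we get
\[
 \nu(Q_1\cup Q_2)\le\sqrt{2(1-\delta)}<s.
\]

We now construct a better measure. Let $T$ be the increasing homeomorphism of
$[0,1]$ that sends $\frac12+s$ to $\frac12$ and is affine on either side of that
point. Let $\nu'$ be the image of $\gamma$ under $T\times T$. Then
$\cO(\nu')=\gamma$, so $t_{21}(\nu')=\delta$. Each marginal of $\nu'$ has density
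$1\pm2s$, and hence relative entropy at most $4s^2$. Since $\gamma$ has uniform
marginals, $\nu'(Q_1)=\gamma([0,\frac12+s]^2)\ge2s$.

For any probability measure $\rho\ll\lambda$,
\[
 D(\rho|\mu_\ell)=D(\rho|\lambda)-\log(1-\ell)-\kappa\,\rho(Q_1\cup Q_2).
\]
Together with \eqref{eq:marg} and $s\le\kappa/8$, this gives
\[
 D(\nu'|\mu_\ell)-D(\nu|\mu_\ell)<8s^2-2\kappa s+\kappa s\le0,
\]
which contradicts the optimality of $\nu$.
\end{proof}

\appendix
\section{Results from real analytic geometry}\label{app}

We say \emph{definable} for definable in the o-minimal structure
$\R_{\mathrm{an}}$, and use the following facts \cite{DM}. A function that is
real analytic near a compact polytope is definable on that polytope. Definability
is preserved by images, preimages, and maxima or minima over definable families.
A definable set has finitely many connected components. The domain of a definable
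function is a finite union of definable analytic submanifolds, on each of which
the function is analytic. A bounded definable function of one variable has
convergent one-sided Puiseux expansions.

We also use the following consequence of resolution of singularities
\cite[Chapter 7]{AGV}. Let $\psi\ge0$ be real analytic on an open set
$\Omega\subset\R^N$, and not identically zero on any component. For smooth $f$
with compact support in $\Omega$, the integral $\int fe^{-n\psi}$ has an
asymptotic expansion in terms $n^{-\alpha}(\log n)^b$. Here $\alpha$ runs through
finitely many arithmetic progressions of positive rationals, and $0\le b<N$ is an
integer.

\begin{lemma}\label{lem:laplace}
Let $N\ge1$, and let $\psi\ge0$ be real analytic on an open set
$\Omega\subset\R^N$, with a non-empty compact zero set $Y$. Let
$\cK\subset\Omega$ be a compact neighborhood of $Y$. There are a rational
$a\ge0$, an integer $b\ge0$ and a non-zero finite measure $\omega$ on $Y$ with
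the following property. If $A$ is continuous on $\cK$ and
$\max_{\cK\cap n^{-1}\mathbb Z^N}|A_n-A|\to0$, then
\[
 n^{-N/2}\sum_{\xi\in\cK\cap n^{-1}\mathbb Z^N}A_n(\xi)e^{-n\psi(\xi)}
 =n^a(\log n)^b\Big(\int A\,d\omega+o(1)\Big).
\]
\end{lemma}

\begin{proof}
Since $Y$ is compact, $\psi$ vanishes identically on no component of $\Omega$.
Take a smooth $\chi\ge0$ supported in $\cK$ and equal to $1$ near $Y$. Near a
zero $\xi_0$ we have $\psi\le C|\xi-\xi_0|^2$, so
$\int\chi e^{-n\psi}\ge cn^{-N/2}$. The expansion of this integral therefore has
a leading term $c'n^{-\alpha}(\log n)^b$, with $c'>0$ and $\alpha\le N/2$.

For smooth $f$ we have $|\int f\chi e^{-n\psi}|\le\|f\|_\infty\int\chi e^{-n\psi}$,
so the expansion of $\int f\chi e^{-n\psi}$ has no larger term. Hence the
measures $n^\alpha(\log n)^{-b}\chi e^{-n\psi}d\xi$ converge weakly to a measure
$\omega$ of mass $c'$. It is carried by $Y$.

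It remains to compare the sum with the integral. Since $\psi\ge0$, Taylor's
formula gives $|\nabla\psi|^2\le C\psi$ near $Y$. So $n\psi$ varies by
$O(n^{-1/4})$ on each lattice cube of side $1/n$ that meets
$\cK\cap\{\psi\le n^{-1/2}\}$. The other cubes contribute $O(n^Ne^{-\sqrt n})$.
Each cube has volume $n^{-N}$, and the lemma follows with $a=N/2-\alpha$.
\end{proof}

\end{document}
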